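# A solution of Plotkin's problems on dimension subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $D_{48c^7+1}(G)\subseteq\gamma_{c+1}(G)$ for every group $G$ and every $c\ge1$, where $D_n(G)$ is the $n$th integral dimension subgroup. In particular, $D_\omega(G)=\gamma_\omega(G)$. This answers two questions posed by Plotkin in 1973. We also answer both questions for Lie rings.

## 1. Introduction

Let $\Delta(G)$ be the augmentation ideal of $\mathbb Z[G]$. The dimension subgroup $D_n(G)=G\cap(1+\Delta(G)^n)$ contains the lower central subgroup $\gamma_n(G)$. Write $D_\omega$ and $\gamma_\omega$ for the intersections of the two series. Plotkin [Pl] asked:

1. Is $D_\omega(G)=\gamma_\omega(G)$ for every group $G$?
2. For each $c$, is there an $m(c)$ such that $D_{m(c)}(G)=1$ for every nilpotent group $G$ of class at most $c$?

For a Lie ring $L$, put $D_n(L)=L\cap\varpi^n$, where $\varpi$ is the augmentation ideal of the universal enveloping ring [BP]. Ionin, Mikhailov and Petrov [IMP, §1.3] record both questions as open in October 2026, for groups and for Lie rings.

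**Previous results.** One has $D_n=\gamma_n$ for $n\le3$, but not for $n=4$ (Rips [R]). Sjogren [S] proved that the exponent of $D_n(G)/\gamma_n(G)$ divides an integer that depends only on $n$ and whose prime factors are less than $n$. Bartholdi and Mikhailov [BM] showed that every abelian group of bounded exponent embeds in some such quotient.

A torsion-free group of class $c$ has $D_{c+1}=1$ (Jennings [J2]). A finitely generated metabelian group has $D_n=\gamma_n$ beyond a bound depending on the group (Gupta, Hales and Passi [GHP]). For *metabelian Lie rings*, [IMP] answers both questions with the bound $D_{2c-1}(L)\subseteq\gamma_{c+1}(L)$ for $c\ge2$, which is sharp for $c\ge 4$.

**New results.** We answer both questions affirmatively, with no restriction on the group or Lie ring.

**Theorem A.** *For every group $G$ and every $c\geq 1$,*
$$D_{48c^7+1}(G)\subseteq\gamma_{c+1}(G).$$
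*Consequently $D_\omega(G)=\gamma_\omega(G)$.*

**Theorem B.** *There is a positive integer $\kappa$ such that $D_{\kappa c^{10}}(L)\subseteq\gamma_{c+1}(L)$ for every Lie ring $L$ and every $c\ge1$. Consequently $D_\omega(L)=\gamma_\omega(L)$.*

By Theorem A, every nilpotent group of class $c$ embeds in the adjoint group $1+J$ of a ring with $J^{48c^7+1}=0$, namely $J=\Delta(G)/\Delta(G)^{48c^7+1}$. We have not tried to optimize the exponents.

**Method.** Our argument resembles a device that Mikhailov and Passi use on Gupta's three normal subgroup problem [MP, Lemma 2.1 and Theorem 5.2]. They project a relation in a group ring, along a transversal, into the group ring of a normal subgroup, where it can be analysed.

We project onto a subgroup $H$ on which the logarithm is well behaved. An arbitrary transversal gives no control over powers of the augmentation ideal. The main work is to replace it by a *polynomial* map, of degree bounded in terms of $c$, that respects the relations of the group. Isolators appear in [MP]; here we use isolators of prescribed finite depth. We do not need the homological computations of [MP]. For Lie rings, the Poincaré–Birkhoff–Witt (PBW) projection takes the place of the transversal.

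## 2. Preliminaries

Let $V$ be a $d$-dimensional Lie algebra over $\mathbb Q_p$, nilpotent of class at most $c$. A *lattice* is a finitely generated $\mathbb Z_p$-submodule that spans $V$.

The Baker–Campbell–Hausdorff product $*$ makes $V$ a group. Its identity is $0$, its powers are $x^t=tx$, and conjugation by $x$ is the linear map $\operatorname{Ad}x=\exp(\operatorname{ad}x)$. We use the following standard estimate.

**(BCH)** *The product $x_1*\dots*x_r$ equals $x_1+\dots+x_r$ plus a universal linear combination of Lie monomials of lengths $2\le k\le c$. The coefficients in length $k$ have $p$-adic valuation at least $-(k-1)/(p-1)$. In particular, they lie in $p^{1-k}\mathbb Z_p$.*

For $r=2$ see [Bo, Ch. II, §8]. The general case follows by substitution, which preserves the bound.

**Lemma 2.1.** *A polynomial function $f$ on $V$ of degree at most $k$ is killed by any composite of $ck+1$ operators of the forms*
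$$\nabla_yf(x)=f(x*y)-f(x),\qquad \partial_yf(x)=\tfrac{d}{d\lambda}f(x*\lambda y)\big|_{\lambda=0}\qquad(y\in V).$$

*Proof.* Choose a basis adapted to the lower central series of $V$. Give weight $i$ to the coordinates belonging to $\gamma_i(V)/\gamma_{i+1}(V)$. If $\xi$ is a coordinate of weight $i$, then $\xi(x*y)-\xi(x)$ has weighted degree less than $i$ in $x$, because every term of $x*y-x$ contains $y$. Hence both operators lower weighted degree. The weighted degree of $f$ is at most $ck$. ∎

**Lemma 2.2.** *Let $W$ be a lattice with $[W,W]\subseteq pW$.*

*(a) If $x\in p^iW$ and $y\in p^jW$ with $i,j\ge0$, then $x*y-x-y$ and the group commutator of $x$ and $y$ lie in $p^{i+j}W$.*

*(b) Let $y_1,\dots,y_d$ be a basis of $W$, with coordinate map $\eta:V\to\mathbb Q_p^d$. There are series $\Psi_i\in\mathbb Z_p[[X_1,\dots,X_d]]$ without constant term such that*
$$\Psi_i\big(\eta(s_1y_1*\dots*s_dy_d)\big)=s_i,$$
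*both formally and for all $s\in(p\mathbb Z_p)^d$.*

*Proof.* A Lie monomial of length $k$ in elements of $W$ lies in $p^{k-1}W$. This cancels the denominators in (BCH) and gives (a). It also shows that $s\mapsto\eta(s_1y_1*\dots*s_dy_d)$ is a polynomial map over $\mathbb Z_p$ with no constant term and with identity linear part. Take $\Psi$ to be its formal inverse. ∎

## 3. Groups: reduction and lattice estimates

To prove Theorem A, we may assume that $G$ has class at most $c$, and must show that $D_{48c^7+1}(G)=1$.

An element of $D_n(G)$ lies in $D_n$ of a finitely generated subgroup. Finitely generated nilpotent groups are residually of prime-power order. So we may assume that $G$ is a finite $p$-group. If $c\le2$ or $p>c$, then $D_{c+1}(G)=1$ by the results quoted in §1. We therefore assume
$$c\ge3,\qquad p\le c.$$
Let $a$ be the least integer with $p^a\ge2c$, and put $\beta=a(c-1)$.

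Write $G=F/R$, where $F$ is a free nilpotent pro-$p$ group of class $c$ and finite rank. By the Mal'cev correspondence, $F$ is a compact open subgroup of a group $(V,*)$ as in §2. Let $\Lambda$ and $\Gamma$ be the $\mathbb Z_p$-spans of $F$ and $R$ in $V$. They are *invariant* lattices, meaning that they are stable under $\operatorname{Ad}F$.

**Lemma 3.1.** *Let $M$ be an invariant lattice.*

*(a) A Lie monomial of length $k$ with one entry in $M$ and all other entries in $\Lambda$ lies in $p^{(1-a)(k-1)}M$.*

*(b) If $x\in\Lambda$ and $u\in\Lambda\cap M$, then $x*u-x$ and $(-x)*(x+u)$ lie in $p^{-\beta}M$.*

*(c) Any $*$-product of elements of $\Lambda\cap M$ lies in $p^{-\beta}M$.*

*Proof.* For $x\in F$ we have
$$\operatorname{ad}x=\sum_{1\le k<c}(-1)^{k-1}(\operatorname{Ad}x-1)^k/k .$$
Since $c<p^a$, this gives $[\Lambda,M]\subseteq p^{1-a}M$. The same holds with $M=\Lambda$, and (a) follows by induction.

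Expand the expressions in (b) and (c) by (BCH). Every nonzero monomial has an entry in $M$. So the terms of length $k\le c$ lie in $p^{-a(k-1)}M\subseteq p^{-\beta}M$. ∎

Let $H$ be the Zassenhaus subgroup
$$H=\big\langle g^{p^j}: g\in\gamma_i(F),\ ip^j\ge2c\big\rangle .$$
It is normal in $F$. It contains all $p^a$th powers, so it is open. The next lemma is a form of Lazard's correspondence [La].

**Lemma 3.2.** *Let $S$ be an open normal subgroup of $F$. Then $S\cap H$ is a lattice, and $h*s-h\in S\cap H$ for all $h\in H$ and $s\in S\cap H$. In particular,*
$$p^a\Lambda\subseteq H,\qquad p^a\Gamma\subseteq R\cap H. \tag{1}$$

*Proof.* Put $\mathbf p=p$ for odd $p$, and $\mathbf p=4$ for $p=2$. Let $M$ be any invariant lattice.

Take $g\in\gamma_i(F)$ and $j$ with $ip^j\ge2c$. Then $(\operatorname{Ad}g-1)^k=0$ unless $k<c/i\le p^j/2$. For $1\le k<p^j/2$, the coefficient $\binom{p^j}{k}$ is divisible by $p^{j-v_p(k)}>2$, and hence by $\mathbf p$. So $g^{p^j}$ acts trivially on $M/\mathbf pM$, and therefore all of $H$ does. Taking logarithms gives $[h,M]\subseteq\mathbf pM$ for $h\in H$. Now (BCH) yields
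$$h*s-h-s\in pM\qquad(h\in H,\ s\in H\cap M). \tag{2}$$

Let $M$ be the span of $T=S\cap H$. By (2), the map $T\to M/pM$ is a homomorphism. Its image spans, so it is surjective.

Let $u\in M$, and suppose that $s_k\in T$ satisfies $u-s_k\in p^kM$; we start with $s_0=0$. Choose $s\in T$ with $u-s_k-p^ks\in p^{k+1}M$. By (2) for the lattice $p^kM$, the element $s_{k+1}=s_k*(p^ks)$ of $T$ satisfies $u-s_{k+1}\in p^{k+1}M$. Since $T$ is closed, $u\in T$.

Thus $T=M$, and (2) gives the second assertion. For (1), take $S=F$ and $S=R$. ∎

We next define the isolators of $R$ of finite depth:
$$E_{-1}=\{0\},\qquad E_m=\langle x\in F: x^{p^m}\in R\rangle\quad(m\ge0).$$
They form an increasing chain of normal subgroups, with $E_0=R$ and $E_m=F$ for large $m$. We need two facts:
$$x^{p^{m+ac}}\in R\quad\text{for }x\in E_m,\ m\ge0, \tag{3}$$
$$F\cap p^{a-m}\Gamma\subseteq HE_m\quad\text{for }m\ge-1. \tag{4}$$
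For (3), Lemma 3.1(c) gives $E_m\subseteq p^{-m-\beta}\Gamma$, and then (1) applies. Statement (4) also follows from (1): its left side lies in $E_m$ if $m\ge0$, and in $H$ if $m=-1$.

## 4. Approximate polynomial coordinates

Put $C=a(2c^2+4c-2)$.

**Proposition 4.1.** *For each $m\ge-1$ there are elements $e_1,\dots,e_k\in F$ and polynomials $T_1,\dots,T_k:V\to\mathbb Q_p$ of degree at most $2c$, vanishing at $0$, such that for all $x\in F$ and $r\in R$:*

*(i) $T_i(x)\in\mathbb Z_p$;*

*(ii) $x$ and $e_1^{T_1(x)}*\dots*e_k^{T_k(x)}$ have the same image in $F/HE_m$;*

*(iii) $T_i(x*r)-T_i(x)\in p^{m-C}\mathbb Z_p$.*

*Proof.* **Step 1: an auxiliary lattice.** Put
$$m'=m-\beta-2ac^2,\qquad\Lambda'=\Lambda\cap p^{-m'}\Gamma,\qquad B=a(2c+1).$$
The integer $m'$ may be negative. Let $W$ be $p$ times the $\mathbb Z_p$-Lie subalgebra generated by $p^{-a-1}\Lambda+p^{-B-1}\Lambda'$. Then $W$ is a lattice, and
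$$[W,W]\subseteq pW,\qquad\Lambda\subseteq p^aW,\qquad\Lambda'\subseteq p^BW.$$

Consider $p$ times a Lie monomial of length $l\le c$ in these generators, and apply Lemma 3.1(a). If all entries come from $p^{-a-1}\Lambda$, the result lies in $p^{a-2al}\Lambda$. Otherwise it lies in $p^{a-(B+a)l}\Lambda'$. Hence
$$p^{2ac}W\subseteq p^a\Lambda+p^{a-2ac^2}\Lambda'\subseteq p^a\Lambda+p^{a-m+\beta}\Gamma .$$

Let $e\in F\cap p^{2ac}W$, and write $e=u+u'$ with $u\in p^a\Lambda\subseteq H$ and $u'\in\Lambda\cap p^{a-m+\beta}\Gamma$. Lemma 3.1(b) gives $(-u)*e\in F\cap p^{a-m}\Gamma$. By (4),
$$F\cap p^{2ac}W\subseteq HE_m. \tag{5}$$

**Step 2: an ordered basis.** We follow Lazard's construction [La]. For $n\ge1$ put $F_n=F\cap p^nW$. By Lemma 2.2(a), these subgroups form a central series of $F=F_1$, and $x\mapsto p^{-n}x+pW$ is a homomorphism $F_n\to W/pW$ with kernel $F_{n+1}$. Call its image $\bar F_n$. Taking $p$th powers shows that $\bar F_n\subseteq\bar F_{n+1}$. Since $F$ is open, $\bar F_n=W/pW$ for large $n$.

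We can therefore choose a basis $y_1,\dots,y_d$ of $W$ and integers $1\le n_1\le\dots\le n_d$ such that $e_i=p^{n_i}y_i$ lies in $F$, and the $y_i$ with $n_i\le n$ give a basis of $\bar F_n$ for every $n$.

We claim that every $x\in F$ has the form
$$x=e_1^{t_1}*\dots*e_d^{t_d},\qquad t_i\in\mathbb Z_p. \tag{6}$$
Suppose (6) holds modulo $F_n$. Modulo $F_{n+1}$, the error is a product of powers of the elements $e_i^{p^{n-n_i}}$ with $n_i\le n$. These elements are central modulo $F_{n+1}$. So changing the corresponding $t_i$ by multiples of $p^{n-n_i}$ makes (6) hold modulo $F_{n+1}$. The corrections converge, which proves the claim.

Let $k$ be the number of indices with $n_i\le2ac$. By (5), $e_i\in HE_m$ for $i>k$.

**Step 3: truncation.** Choose a basis $v_1,\dots,v_d$ of $\Lambda$ and integers $m_j\ge 0$ such that the $p^{m_j}v_j$ form a basis of $\Gamma$. Write $x=\sum x_jv_j$. For $x$ as in (6), Lemma 2.2(b) gives
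$$p^{n_i}t_i=\Psi_i\Big(\sum_jx_j\eta(v_j)\Big).$$
Every vector $\eta(v_j)$ is divisible by $p^a$. If $m_j\le m'$, then $v_j\in\Lambda'$, so $\eta(v_j)$ is divisible by $p^B$.

Let $\Psi_i^{\le 2c}$ be the part of $\Psi_i$ of degree at most $2c$. For $i\le k$ define
$$P_i(x)=\Psi_i^{\le2c}\Big(\sum_{m_j>m'}x_j\eta(v_j)\Big),\qquad T_i=p^{-n_i}P_i .$$
For $x\in F$ we have $P_i(x)\equiv p^{n_i}t_i\pmod{p^B}$. Since $B-n_i\ge a$, it follows that $T_i(x)\equiv t_i\pmod{p^a}$. This proves (i). It also proves (ii), because $H$ contains all $p^a$th powers.

The polynomial $P_i$ has coefficients in $\mathbb Z_p$ and involves only the $x_j$ with $m_j>m'$. By Lemma 3.1(b), $x*r-x\in p^{-\beta}\Gamma$. So replacing $x$ by $x*r$ changes each of these coordinates by an element of $p^{m'-\beta}\mathbb Z_p$, and the coordinates stay in $\mathbb Z_p$. Therefore
$$T_i(x*r)-T_i(x)\in p^{m'-\beta-2ac}\mathbb Z_p=p^{m-C}\mathbb Z_p.\qquad∎$$

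## 5. Proof of Theorem A

### 5.1. A transversal adapted to the isolators

We use Jennings' theorem [J1]; see also [Pa, Chs. 3 and 11].

> Let $Q$ be a finite $p$-group, let $I$ be the augmentation ideal of $\mathbb F_p[Q]$, and put $Q_n=\prod_{ip^j\ge n}\gamma_i(Q)^{p^j}$. The factors $Q_n/Q_{n+1}$ are elementary abelian. List representatives of bases of the successive factors as $g_1,\dots,g_s$, and give weight $w_j=n$ to those from $Q_n/Q_{n+1}$. Then the ordered products $\prod(g_j-1)^{\alpha_j}$ with $0\le\alpha_j<p$ and $\sum\alpha_jw_j\ge n$ form a basis of $I^n$.

Take $Q=F/H$. Then $Q_{2c}=1$, so all weights are less than $2c$. Let $N_m$ be the image of $E_m$ in $Q$.

Choose the basis of each $Q_n/Q_{n+1}$ to be adapted to the increasing chain formed by the images of the subgroups $Q_n\cap N_m$. If the $j$th basis vector first appears at $m=\ell_j\ge0$, represent it in $Q_n\cap N_{\ell_j}$ and lift it to an element $g_j\in E_{\ell_j}$.

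Each $x\in F$ is congruent modulo $H$ to a unique product
$$g_1^{\chi_1(x)}*\dots*g_s^{\chi_s(x)},\qquad\chi_j(x)\in\{0,\dots,p-1\}.$$
The digit functions $\chi_j$ have two properties.

**(D1)** *The linear extension of $\chi_j\bmod p$ to $\mathbb F_p[Q]$ kills $I^{2c}$.*

Indeed, expanding $\prod(1+(g_i-1))^{\chi_i}$ shows that this functional is the coefficient of $g_j-1$ in the Jennings basis.

**(D2)** *The function $\chi_j$ factors through $F/HE_{\ell_j-1}$.*

Indeed, $|N_m|=p^{\#\{i:\ell_i\le m\}}$ by construction. The ordered products $\prod_{\ell_i>m}g_i^{\alpha_i}$ with $0\le\alpha_i<p$ cover $Q/N_m$. By counting, they do so bijectively. So $\chi_i$ factors through $Q/N_m$ whenever $\ell_i>m$.

### 5.2. Replacing digits by polynomials

**Proposition 5.1.** *For each $j$ there is a polynomial $\tau_j:V\to\mathbb Q_p$ of degree at most $48c^5$, with $\tau_j(0)=0$, such that for all $x\in F$ and $r\in R$:*

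*(i) $\tau_j(x)\in\chi_j(x)+p^a\mathbb Z_p$;*

*(ii) if $\ell_j\ge1$, then $\tau_j(x*r)-\tau_j(x)\in p^{\ell_j+ac}\mathbb Z_p$.*

*Proof.* Apply Proposition 4.1 with $m=\ell_j-1$. For $t_1,\dots,t_k\in\mathbb Z_p$ we have the finite expansion
$$\prod_i e_i^{t_i}=\sum_\alpha\ \prod_i\binom{t_i}{\alpha_i}\ \prod_i(e_i-1)^{\alpha_i}\qquad\text{in }\mathbb F_p[Q].$$
Apply $\chi_j$ with $t_i=T_i(x)$. By (D1), (D2) and Proposition 4.1(ii), there are integers $\lambda_\alpha$ such that
$$S(x)=\sum_{0<|\alpha|<2c}\lambda_\alpha\prod_i\binom{T_i(x)}{\alpha_i}$$
satisfies $S(x)\in\chi_j(x)+p\mathbb Z_p$ for all $x\in F$. Also $S(0)=0$ and $\deg S\le4c^2$.

For $t,u\in\mathbb Z_p$ and $n<p^a$, Vandermonde's identity and the formula $\binom ui=\frac ui\binom{u-1}{i-1}$ give
$$\binom{t+u}{n}-\binom tn\in p^{1-a}u\,\mathbb Z_p .$$
With Proposition 4.1(iii), this yields
$$S(x*r)-S(x)\in p^{\ell_j-C-a}\mathbb Z_p. \tag{7}$$

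The loss of precision in (7) is bounded in terms of $c$. We recover it by composing with a contracting polynomial. Put $K=4ac^2$. Since $c\ge3$,
$$K\ge a(2c^2+5c-1)=C+a+ac.$$
By the Chinese remainder theorem, there is $q\in\mathbb Z_p[X]$ of degree less than $p(K+1)$ with
$$q(X)\equiv i\pmod{(X-i)^{K+1}}\qquad(i=0,\dots,p-1).$$
For $u,u'\in i+p\mathbb Z_p$ we then have
$$q(u)\in i+p^{K+1}\mathbb Z_p,\qquad q(u)-q(u')\in p^K(u-u')\mathbb Z_p. \tag{8}$$

Put $\tau_j=q\circ S$. Then $\tau_j(0)=0$, and (i) holds. If $\ell_j\ge1$, then $\chi_j(x*r)=\chi_j(x)$ by (D2). So $S(x*r)$ and $S(x)$ are congruent modulo $p$, and (7) and (8) give (ii).

Finally, $pa\le p^{a-1}+p\le3c-1$. Hence $p(K+1)\le12c^3$, and $\deg\tau_j\le48c^5$. ∎

### 5.3. The projection

Define maps $V\to V$ by
$$\sigma(x)=g_1^{\tau_1(x)}*\dots*g_s^{\tau_s(x)},\qquad\rho(x)=\sigma(x)^{-1}*x .$$
Since $V$ has class at most $c$, the map $\rho$ is polynomial of degree at most $48c^6$, however large $s$ is. Also $\rho(0)=0$. By Proposition 5.1(i), $\rho(F)\subseteq H$.

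Let $x\in F$ and $r\in R$. Corresponding factors of $\sigma(x*r)$ and $\sigma(x)$ agree modulo $R$. For $\ell_j=0$ this holds because $g_j\in R$. For $\ell_j\ge1$ it follows from (3) and Proposition 5.1(ii). Thus $\rho(x*r)$ and $\rho(x)$ are elements of $H$ in the same coset of $R\cap H$. By Lemma 3.2, $R\cap H$ is an additive subgroup of $V$, and
$$\rho(x*r)-\rho(x)\in R\cap H. \tag{9}$$

Put $n=48c^7+1$, and let $z\in F$ map into $D_n(G)$. Write $[x]$ for the element of $\mathbb Z[F]$ corresponding to $x\in F$. Then $[z]-[0]$ is the sum of an element of $\Delta(F)^n$ and an integer combination of differences $[x*r]-[x]$.

By Lemma 2.1, the linear extensions of $\tau_j$ and $\rho$ to $\mathbb Z[F]$ kill $\Delta(F)^n$. Apply them to $[z]-[0]$.

- Proposition 5.1(ii) gives $\tau_j(z)\in p^{\ell_j+ac}\mathbb Z_p$ whenever $\ell_j\ge1$. By (3), $\sigma(z)\in R$.
- Relation (9) gives $\rho(z)\in R\cap H$.

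Hence $z=\sigma(z)*\rho(z)\in R$. So $D_n(G)=1$, and Theorem A is proved. ∎

## 6. Proof of Theorem B

This section uses only §2, and its other notation is independent of §§3–5. The prime $p$ is arbitrary, and all implied constants are absolute.

We may assume that $L$ is finitely generated and has class at most $c$. Its additive group is then finitely generated, so the quotients $L/p^kL$, over all prime powers, separate its elements. Thus we may assume that $L=\Lambda/\Gamma$, where $\Lambda$ is a free nilpotent $\mathbb Z_p$-Lie algebra of class $c$ and finite rank, and $\Gamma$ is an ideal of finite index.

Put $V=\mathbb Q_p\otimes\Lambda$. Let $U$ be the enveloping $\mathbb Z_p$-algebra of $\Lambda$, with augmentation ideal $\varpi$. It suffices to prove
$$\Lambda\cap(U\Gamma+\varpi^n)=\Gamma\quad\text{for some }n=O(c^{10}). \tag{10}$$

### 6.1. The PBW projection

Put $\Lambda_i=\gamma_i(\Lambda)+p\Lambda$, $\Gamma_1=\Gamma$ and $\Gamma_{i+1}=[\Gamma_i,\Lambda]+p\Gamma$. Then $\Lambda_{c+1}=p\Lambda$ and $\Gamma_{c+1}=p\Gamma$.

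Given two chains of lattices, each stable under multiplication by $p^{\pm1}$, there is a decomposition of $V$ into lines that splits every lattice in both chains [GI]. Equivalently, any two simplices of the building of $\mathrm{GL}(V)$ lie in a common apartment. So $\Lambda$ has a basis $v_1,\dots,v_d$ whose coordinate projections $\pi_j$ preserve every $\Lambda_i$ and every $\Gamma_i$. In particular, $\Gamma=\bigoplus p^{m_j}\mathbb Z_pv_j$ for some integers $m_j\ge0$.

Let $x=\sum x_jv_j$, with indeterminates $x_j$. Identify the dual of $U\otimes\mathbb Q_p$ with $\mathbb Q_p[[x_1,\dots,x_d]]$ by $f\mapsto f(\exp x)$. The derivation $\partial_y$ of Lemma 2.1 then becomes $(\partial_yf)(u)=f(uy)$. Hence *polynomials of degree at most $k$ kill $\varpi^{ck+1}$*.

Let $A$ be the set of $f$ with $f(U)\subseteq\mathbb Z_p$. For any basis $e_1,\dots,e_d$ of $\Lambda$, there are unique series $s_i$ without constant term such that $x=s_1e_1*\dots*s_de_d$. Write $s^{[\alpha]}=\prod s_i^{\alpha_i}/\alpha_i!$ and $e^\alpha=e_1^{\alpha_1}\cdots e_d^{\alpha_d}\in U$. Then
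$$f=\sum_\alpha f(e^\alpha)\,s^{[\alpha]}. \tag{11}$$
So $A$ is the ring of divided power series over $\mathbb Z_p$ in the $s_i$. In particular, if $f\in A$ has no constant term, then $f^k/k!\in A$.

For $m\in\mathbb Z$ and $k\ge0$ put
$$A_m=\{f\in A:\partial_rf\in p^mA\text{ for all }r\in\Gamma\},$$
$$\mathcal M_k=\{u\in A\otimes\Lambda:\partial_ru\in A\otimes p^{-k}\Gamma\text{ for all }r\in\Gamma\}=\bigoplus_jA_{m_j-k}\,v_j .$$
By the Leibniz rule, $A_m$ is a ring, and it contains the divided powers of its elements without constant term. Likewise, $\mathcal M_k$ is closed under brackets and under the $\pi_j$. We have $p^k\mathcal M_k\subseteq\mathcal M_0$. The elements of $\mathcal M_0$ are exactly the linear maps $U\to\Lambda$ that send $U\Gamma$ into $\Gamma$.

Define series $t_j$ by $x=t_1v_1*\dots*t_dv_d$, and put $t=\sum t_jv_j$. By (11), $t:U\to\Lambda$ is the projection onto the ordered monomials of length one in the $v_j$. In particular, $t$ is the identity on $\Lambda$.

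The PBW theorem holds for every Lie algebra over a principal ideal domain [Hi]. It says here that $U/U\Gamma$ is the direct sum of the cyclic modules generated by the ordered monomials, and that $v_j$ has order $p^{m_j}$ in it. Thus $t\in\mathcal M_0$. By (BCH), $x\in p^{1-c}\mathcal M_0$, that is,
$$x_j\in p^{1-c}A_{m_j}. \tag{12}$$

We also have
$$t(\varpi^{4c})\subseteq p^2\Lambda. \tag{13}$$
To see this, give $v_j$ the weight $\max\{i:v_j\in\Lambda_i\}$, which lies between $1$ and $c$, and give $p$ the weight $2c$. Since $[\Lambda_i,\Lambda_k]\subseteq\Lambda_{i+k}$, rewriting a word in the $v_j$ in terms of ordered monomials never lowers weight. A term $p^kv_j$ of weight at least $4c$ has $k\ge2$, and (13) follows.

We will approximate $t$ modulo $p\mathcal M_0$ by a polynomial of bounded degree.

### 6.2. A first approximation

Put $\mu=c(c+1)+2$, $B=\mu+c+1$ and $C=c(B+1)+\mu+2=O(c^3)$. Write $\mathcal M=\mathcal M_C$.

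**Lemma 6.1.** *There is a polynomial $\tau=\sum\tau_jv_j$ without constant term, of degree at most $\delta=4c(\mu+1)$, such that $t-\tau\in p^2\mathcal M$.*

*Proof.* Fix $j$, and put $m=m_j-c(B+1)$ and $\Lambda'=\Lambda\cap p^{-m}\Gamma$. Let $W$ be $p$ times the $\mathbb Z_p$-Lie subalgebra generated by $p^{-c-1}\Lambda+p^{-B-1}\Lambda'$. Since $\Lambda'$ is an ideal of $\Lambda$,
$$[W,W]\subseteq pW,\quad\Lambda\subseteq p^cW,\quad\Lambda'\subseteq p^BW,\quad p^\mu W\subseteq p^2\Lambda+p^{2-m_j}\Gamma .$$

Choose a basis $y_i$ of $W$ such that the elements $e_i=p^{n_i}y_i$ form a basis of $\Lambda$. Let $s_i$ be the corresponding series in (11). If $n_i\ge\mu$, the last inclusion gives $t_j(Ue_iU)\subseteq p^2\mathbb Z_p$. Together with (11) and (13), this shows that
$$t_j\equiv{\sum_\alpha}'\,t_j(e^\alpha)s^{[\alpha]}\pmod{p^2A},$$
where the sum runs over those $\alpha$ with $0<|\alpha|<4c$ that are supported on $\{i:n_i<\mu\}$.

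By Lemma 2.2(b), $p^{n_i}s_i=\Psi_i\big(\sum_lx_l\eta(v_l)\big)$. By (12), the entries of $x_l\eta(v_l)$ lie in $pA_{m_l}$. If $m_l\le m$, then $v_l\in\Lambda'$, and these entries lie in $p^{\mu+2}A$. Hence the polynomial
$$P_i=\Psi_i^{\le\mu+1}\Big(\sum_{m_l>m}x_l\eta(v_l)\Big)$$
lies in $A_m$ and is congruent to $p^{n_i}s_i$ modulo $p^{\mu+2}A$.

For $n_i<\mu$, put $T_i=p^{-n_i}P_i$. Then $T_i\equiv s_i\pmod{p^2A}$ and $T_i\in A_{m-\mu}$. Neither $T_i$ nor $s_i$ has a constant term, so their divided powers are also congruent modulo $p^2A$. Therefore
$$\tau_j={\sum_\alpha}'\,t_j(e^\alpha)T^{[\alpha]}$$
has degree at most $\delta$ and satisfies $t_j-\tau_j\in p^2A\cap A_{m-\mu}\subseteq p^2A_{m_j-C}$. ∎

### 6.3. Improving the approximation

Write $t=\tau+p^2u$ with $u\in\mathcal M$, and note that $\tau\in\mathcal M$. Define $A$-linear operators on $A\otimes\Lambda$ by
$$\theta_l=\exp(-\tau_l\operatorname{ad}v_l),\qquad J_j=\theta_d\cdots\theta_{j+1}\pi_j,\qquad Y=1-\sum_jJ_j .$$
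Their matrix entries are polynomials of degree at most $c\delta$, because any product of $c$ adjoint maps vanishes.

For $r\in\Gamma$, the operator $\partial_r\theta_l=-(\partial_r\tau_l)(\operatorname{ad}v_l)\theta_l$ maps $A\otimes\Lambda$ into $A\otimes p^{-C}\Gamma$. The same is then true of $\partial_rJ_j$ and $\partial_rY$. Hence $J_j$ and $Y$ preserve $\mathcal M$.

The operator $Y=\sum_j(1-\theta_d\cdots\theta_{j+1})\pi_j$ maps $A\otimes\Lambda_i$ into $A\otimes\Lambda_{i+1}$, and $A\otimes\Gamma_i$ into $A\otimes\Gamma_{i+1}$. So $Y^c$ is divisible by $p$ both on $A\otimes\Lambda$ and on $A\otimes\Gamma$. For $w\in\mathcal M$, each term in the Leibniz expansion of $\partial_r(Y^{2c}w)$ contains $c$ consecutive undifferentiated factors $Y$. Therefore
$$Y^{2c}\mathcal M\subseteq p\mathcal M. \tag{14}$$

Consider the polynomial $h=(\tau_1v_1*\dots*\tau_dv_d)^{-1}*x$, of degree at most $c\delta$. In $x=t_1v_1*\dots*t_dv_d$, write each factor as $(\tau_jv_j)*(p^2\pi_ju)$, and move the factors $\tau_jv_j$ to the left. With (BCH), this gives
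$$h=(p^2J_1u)*\dots*(p^2J_du)=p^2(1-Y)u+\sum_{k=2}^cp^{k+1}N_k(u,\dots,u).$$
Here each $N_k:\mathcal M^k\to\mathcal M$ is multilinear, with polynomial coefficients of degree at most $c^2\delta$.

Multiply by $p^{-2}Z$, where $Z=1+Y+\dots+Y^{2c-1}$. We obtain
$$u=u_0+p\sum_{k=1}^c\Xi_k(u,\dots,u), \tag{15}$$
where
$$u_0=p^{-2}Zh,\qquad\Xi_1=p^{-1}Y^{2c},\qquad\Xi_k=-p^{k-2}ZN_k\quad(k\ge2).$$
By (14), every $\Xi_k$ maps $\mathcal M^k$ into $\mathcal M$. Then (15) shows that $u_0\in\mathcal M$. The element $u_0$ and the coefficients of the $\Xi_k$ are polynomials of degree at most $\delta'=3c^2\delta=O(c^5)$.

For $i\ge1$ define
$$u_i=\sum_{k=1}^c\ \sum_{i_1+\dots+i_k=i-1}\Xi_k(u_{i_1},\dots,u_{i_k})\in\mathcal M .$$
By induction on $i$, the element $u_i$ is a polynomial of degree at most $(ci+1)\delta'$. By (15) and induction on $N$,
$$u\equiv\sum_{i<N}p^iu_i\pmod{p^N\mathcal M}.$$
Therefore $f=\tau+p^2\sum_{i<C}p^iu_i$ is a polynomial of degree at most $cC\delta'=O(c^9)$, and
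$$t-f\in p^{C+2}\mathcal M\subseteq p\mathcal M_0 .$$

Thus $f$ is a linear map $U\to\Lambda$ that sends $U\Gamma$ into $\Gamma$. It kills $\varpi^n$ for $n=c^2C\delta'+1=O(c^{10})$. On $\Lambda/\Gamma$ it induces a map $1-p\varphi$, for an additive endomorphism $\varphi$. This map is bijective, because $\Lambda/\Gamma$ is a finite $p$-group.

If $z\in\Lambda\cap(U\Gamma+\varpi^n)$, then $f(z)\in\Gamma$, and so $z\in\Gamma$. This proves (10) and Theorem B. ∎
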